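\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage{fullpage}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Pp{\mathbb{P}}
\def\Aa{\mathbb{A}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cE{\mathcal{E}}
\def\sP{\mathscr{P}}
\def\fp{\mathfrak{p}}
\def\fm{\mathfrak{m}}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
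\newtheorem{defn}[thm]{Definition}

\title[Pointless Specializations of Curves]{Pointless Specializations of Curves:\\ Hilbert Irreducibility, Brauer Classes, and the Hasse Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Hilbert's irreducibility theorem, an irreducible cover of the line of degree $>1$ over a number field has infinitely many fibers without rational points. A problem going back to Schinzel asks whether the same holds for a family of curves with no section. We prove that it does, after one finite extension of the ground field, for every non-isotrivial family of projective curves of genus $\geq 2$ with no geometric section. More precisely, there are a number field $L$ and a nonconstant $\varphi\in L(U)$ such that no fiber above $\varphi(\Pp^1(L))$ has an $L$-rational point. If every geometric fiber has a reduced component, all the fibers above $\varphi(\Pp^1(L))$ can be made to violate the Hasse principle. The proof is unconditional and rests on two further results. The first transfers Brauer--Manin obstructions from global function fields to number fields. The second shows that, over a large field, Brauer classes on one fiber of a pencil extend to the whole pencil after a rational base change.
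\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Hilbert's irreducibility theorem concerns covers of the line whose fibers are finite. Behajaina, D\`ebes and Widmer \cite{BDW26} recently refined its conclusion, obtaining irreducibility over the ring of integers for a set of parameters of positive density. Here we extend its scope, from finite fibers to fibers of dimension one. Theorem \ref{thm:main} is the specialization theorem we are after. It is deduced from two results on Brauer groups. Theorem \ref{thm:transfer} produces one fiber without rational points, over some number field, from an obstruction in characteristic $p$. Theorem \ref{thm:comb} is what turns this one fiber into infinitely many over the same field.

\subsection{On Schinzel's problem}
A \emph{curve} over a field is always smooth, projective and geometrically connected. A \emph{multicurve} is a nonempty finite disjoint union of curves. Let $K$ be a number field and $X$ a curve over $K(T)$. Fix a \emph{model} of $X$, that is, a smooth projective connected surface $\cS$ with a morphism $\cS\to\Pp^1_K$ of generic fiber $X$. Its fiber at $t$ is denoted by $X_t$.

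A $K(T)$-point of $X$ gives a $K$-point of $X_t$ for every $t\in K$. Schinzel's problem \cite[\S 5.1]{Sch00} is about the converse, which we consider in this form:

\vskip 1mm
\noindent
$(*)$ \emph{if $X$ has no $\overline K(T)$-point, is $X_t(K)$ empty for infinitely many $t\in K$?}
\vskip 1mm

\noindent
Schinzel's formulation has an affine equation and an integer parameter. For conics it was settled by Davenport, Lewis and Schinzel \cite{DLS66}. In genus one, it has counterexamples under the Birch and Swinnerton-Dyer conjecture \cite{DKLN21}. In genus $\geq2$, D\`ebes, K\"onig, Legrand and Neftin \cite[\S 1]{DKLN21} regard a positive answer as plausible. A version of $(*)$ for finitely many affine curves at once is the ``working hypothesis'' of D\`ebes \cite{Deb18} in inverse Galois theory. Graber, Harris, Mazur and Starr \cite{GHMS04} ask a weaker question, in which a single pointless fiber is sought, over a number field that may depend on the fiber.

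The difficulty is that the surface $\cS$ is often simply connected and of general type. Its rational points should then be scarce by the Bombieri--Lang conjecture, but there is no general method for proving this.

\begin{defn}
A curve over a field $F$ is \emph{isotrivial} if it becomes isomorphic over $\overline F$ to a curve defined over the algebraic closure of the prime field. A curve $X$ over $K(T)$ is \emph{geometrically locally soluble} if every geometric fiber of its model has a component of multiplicity one.
\end{defn}

We answer $(*)$ for non-isotrivial curves of genus $\geq 2$, at the cost of one finite extension of $K$.

\begin{thm}\label{thm:main}
Let $K$ be a number field. Let $X_1,\dots,X_r$ be non-isotrivial curves of genus $\geq2$ over $K(T)$, none of which has a $\overline K(T)$-point. Let $\Delta\subset\Pp^1_K$ be a finite closed set outside which their models have smooth fibers. Then there exist a finite extension $L/K$ and a nonconstant function $\varphi\in L(U)$, unramified above $\Delta$, such that for every $t\in\varphi(\Pp^1(L))$ and every $i=1,\dots,r$:

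\noindent
{\rm (a)} $t\notin\Delta$ and $X_{i,t}(L)=\emptyset$;

\noindent
{\rm (b)} if $X_i$ is geometrically locally soluble, then $X_{i,t}$ has points over all completions of $L$.
\end{thm}

The point of the statement is that $L$ does not vary with $t$. No assumption is made on the Jacobians, their Mordell--Weil groups or their Tate--Shafarevich groups, and the curves may have divisors of degree one. We obtain an arithmetic criterion for the existence of a section, and a statement that combines with Hilbert's theorem.

\begin{cor}\label{cor:main}
{\rm (1)} A non-isotrivial curve $X$ of genus $\geq 2$ over $K(T)$ has a $\overline K(T)$-point if and only if there is a finite extension $K_0/K$ with the following property: for every finite extension $L/K_0$, the set $X_t(L)$ is nonempty for all but finitely many $t\in L$.

\noindent
{\rm (2)} Let $X_1,\dots,X_r$ be as in Theorem \ref{thm:main}. Let $P_1,\dots,P_s\in K[T,Y]$ be absolutely irreducible and of degree $\geq1$ in $Y$. Then there is a finite extension $L/K$ such that, for infinitely many $t\in L$, all $X_{i,t}(L)$ are empty and all $P_j(t,Y)$ are irreducible in $L[Y]$.
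\end{cor}

Colliot-Th\'el\`ene and Poonen \cite{CTP00} found non-isotrivial pencils of genus one curves all of whose rational fibers violate the Hasse principle. Special hyperelliptic pencils with this property were constructed in \cite{Ngu15,HL23}. Assertion (b) shows that every non-isotrivial, geometrically locally soluble pencil of genus $\geq2$ without geometric section becomes such a pencil after a rational base change over a suitable number field.

Question $(*)$ over $K$ itself remains open: we do not control $L$. Unlike those of \cite{BDW26}, our parameters are not integers, and no positive density is claimed for them.

\subsection{On passing from function fields to number fields}
Over a global function field, the Brauer--Manin obstruction accounts for the rational points of every non-isotrivial curve of genus $\geq2$. This is a theorem of Creutz and Voloch \cite{CV23}, building on Poonen and Voloch \cite{PV10}. It uses descent by Frobenius and has no known analog over number fields. The next result moves such an obstruction into characteristic zero. The word ``obstructs'' is defined in \S\ref{ssec:obs}.

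Let $F$ be a finitely generated field of transcendence degree one over $\Q$, and let $\Gamma$ be a smooth connected affine $\Q$-scheme with function field $F$. Let $R$ be a discrete valuation ring with fraction field $F$, whose residue field $k$ is a global function field of characteristic $p$.

\begin{thm}\label{thm:transfer}
Let $Y\to\Gamma$ be a smooth projective morphism whose generic fiber $Y_F$ is a multicurve, and let $\ul A\in\Br(Y)^n$. Assume that $Y_F$ extends to a smooth projective $R$-scheme $Y_R$, and that $\ul A$ extends to a tuple in $\Br(Y_R)^n$ which obstructs the special fiber $Y_k$. Let $\sP$ be a finite set of prime numbers different from $p$. Then there exist a totally imaginary number field $L$ and a point $\gamma\in\Gamma(L)$ such that:

\noindent
{\rm (a)} $\ul A$ obstructs the $L$-scheme $Y_\gamma$;

\noindent
{\rm (b)} each component of $Y_\gamma$ has points over all completions of $L$ at places above $\sP$.
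\end{thm}

The idea is visible in the algebra $\Q[T]/\big((T^2-T)^e+p\big)$. There $T$ and $T-1$ are units away from two places above $p$, and for large $e$ the completions at these places resemble those of $\F_p(T)$ at $0$ and $1$. If a Brauer class degenerates only at $T=0,1$, the reciprocity law of this algebra therefore imposes on it the same condition as that of $\F_p(T)$. Comparing highly ramified $p$-adic fields with local fields of characteristic $p$ is an idea of Krasner and Deligne \cite{Del84}. Our way of making a horizontal divisor avoid a given closed set comes from Moret-Bailly's work on Skolem problems \cite{MB89}.

\subsection{On extending Brauer classes from a fiber}
An obstruction on one fiber persists on the adelically nearby fibers, provided that its classes are defined on the whole surface. In general they are not. Theorem \ref{thm:comb} shows that, over a large field, they extend after a base change of the form
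$$T=\tau+\frac{c}{m(U)},$$
where $m$ is a polynomial. The graph of this function is a smoothing of a comb. This device is borrowed from Koll\'ar's construction of rational curves over local fields \cite{Kol99}, and is akin to patching over large fields \cite{Pop96}.

Number fields are not large, so the order of the steps matters. We extend the classes over the henselization of $K(T)$ at a prime of $K$, which is large. The base change is then defined over a finite extension $F$ of $K(T)$ that still has a valuation with residue field $\F_q(T)$. Theorem \ref{thm:transfer} specializes the obstruction and the base change together.

\vskip 2mm
Section \ref{sec:brauer} collects the material on Brauer classes and states Theorem \ref{thm:comb}, which is proved in Section \ref{sec:comb}. Theorems \ref{thm:transfer} and \ref{thm:main} are proved in Section \ref{sec:main}. The comparison of local fields needed there (Lemma \ref{lem:limit}) is established in Section \ref{sec:limit}.

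\section{Results on Brauer classes}\label{sec:brauer}

\subsection{Brauer classes}
Cohomology is \'etale, and $\Br(W)$ is the torsion subgroup of $H^2(W,\mathbb G_m)$. All our schemes are quasi-projective over an affine scheme, so these classes are represented by Azumaya algebras (Gabber; see \cite[\S4.2]{CTS21}). Let $\ul A=(A_1,\dots,A_n)\in\Br(W)^n$. Its pullbacks are still denoted by $\ul A$. If $P$ is a point of $W$ with values in a local field, set
$$\inv\ul A(P)=\big(\inv A_1(P),\dots,\inv A_n(P)\big)\in(\Q/\Z)^n.$$
We use the following standard facts \cite[Chapters 6 and 8]{Poo17}.

\vskip 1mm
\noindent
(F1) On a scheme of finite type over a local field, $P\mapsto\inv\ul A(P)$ is locally constant.

\noindent
(F2) If $B$ is a henselian local ring with residue field $\kappa$, then $\Br(B)\to\Br(\kappa)$ is an isomorphism. In particular the ring of integers of a nonarchimedean local field has trivial Brauer group.

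\noindent
(F3) A Brauer class on a multicurve vanishes after a finite extension of the ground field (Tsen).

\subsection{Obstructions}\label{ssec:obs}
Let $W$ be a projective scheme over a global field $k$, and let $\ul A\in\Br(W)^n$. By spreading out and (F2), $\inv\ul A$ vanishes on $W(k_v)$ for all but finitely many places $v$.

\begin{defn}
The tuple $\ul A$ \emph{obstructs} $W$ if no $(P_v)\in\prod_vW(k_v)$ satisfies $\sum_v\inv\ul A(P_v)=0$.
\end{defn}

\noindent
By the reciprocity law, this implies $W(k)=\emptyset$. The theorem of Creutz and Voloch \cite[Theorem 1.1]{CV23} reads as follows. \emph{If $C$ is a non-isotrivial curve of genus $\geq2$ over a global function field $k$, then every point of $\prod_vC(k_v)$ orthogonal to $\Br(C)$ lies in $C(k)$.}

\begin{prop}\label{prop:CV}
Let $Y$ be a multicurve over a global function field $k$, whose components are non-isotrivial of genus $\geq 2$. If $Y(k)=\emptyset$, then some tuple of Brauer classes obstructs $Y$.
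\end{prop}

\begin{proof}
By (F1) and the compactness of $\prod_vY(k_v)$, it suffices to show that each point $(P_v)$ pairs nontrivially with some class. If all the $P_v$ lie on one component, apply the theorem above to that component and extend the class by zero. Otherwise there are a component $C$ and places $v_1,v_2$ with $P_{v_1}\in C$ and $P_{v_2}\notin C$. Take the element of $\Br(k)$ with invariant $1/2$ at $v_1,v_2$ and $0$ elsewhere, pull it back to $C$, and extend it by zero. The sum of its invariants at the $P_v$ is $1/2$.
\end{proof}

\subsection{Main result}
A field $\Omega$ is \emph{large} if every smooth connected $\Omega$-scheme of dimension one that has a rational point has infinitely many. The fraction field of a henselian discrete valuation ring is large \cite{Pop96}. Given $\cS\to\Pp^1$ and a nonconstant rational function $\phi(U)$, write $\cS_\phi\to\Pp^1$ for the base change of $\cS$ by $T=\phi(U)$.

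\begin{thm}\label{thm:comb}
Let $\Omega$ be a large field of characteristic zero and $\cS\to\Pp^1_\Omega$ a projective morphism. Let $\tau\in\Omega$ be such that the fiber $Y$ at $\tau$ is a multicurve, and let $\Delta\subset\Pp^1_\Omega\setminus\{\tau\}$ be a finite closed set. Let $\ul A\in\Br(Y)^n$. Then there is a nonconstant $\phi\in\Omega(U)$, unramified above $\Delta$ and with $\phi(\infty)=\tau$, such that $\ul A$ is the restriction of a tuple in $\Br(\cS_\phi)^n$ to the fiber at $U=\infty$.
\end{thm}

\subsection{Auxiliary lemma}
The next lemma is essentially due to Grothendieck \cite[\S3]{Gro68}. We recall the proof because it is needed for classes whose order is divisible by the residue characteristic.

\begin{lem}\label{lem:lift}
Let $R$ be a henselian discrete valuation ring with residue field $k$ and fraction field of characteristic zero. If $Y_R$ is smooth and projective of relative dimension one over $R$, then $\Br(Y_R)\to\Br(Y_k)$ is surjective.
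\end{lem}

\begin{proof}
An Azumaya algebra on a component of $Y_k$ is a torsor under a smooth group ${\rm PGL}_d$. The obstructions to lifting it modulo the successive powers of the maximal ideal lie in $H^2$ of coherent sheaves on $Y_k$, and these groups are zero. By the existence theorem, the algebra lifts to an Azumaya algebra on $Y_{\widehat R}$. This lift is defined over a finitely generated $R$-subalgebra $R'\subset\widehat R$. By Greenberg's approximation theorem \cite{Gre66}, there is an $R$-homomorphism $R'\to R$ congruent to the inclusion $R'\subset\widehat R$ modulo the maximal ideal. Base change along it gives a lift over $R$.
\end{proof}

\section{Proof of Theorem \ref{thm:comb}}\label{sec:comb}

\subsection{Classes with finite coefficients}
We first lift the $A_i$ to classes $a_i\in H^2(Y,\mu_N)$ that vanish over $\overline\Omega$. Let $N_0\geq1$ kill all the $A_i$. Choose a line bundle $\mathcal L$ on $Y$ having the same degree $d_0\geq1$ on every component, and set $N=N_0d_0$.

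Work on one component $C$ of $Y$. By the Kummer sequence, $A_i$ comes from a class in $H^2(C,\mu_{N_0})$. Let $\delta\in\Z$ represent its image in $H^2(C_{\overline\Omega},\mu_{N_0})=\Z/N_0\Z$. The inclusion $\mu_{N_0}\subset\mu_N$ sends it to a class with image $d_0\delta$ in $H^2(C_{\overline\Omega},\mu_N)=\Z/N\Z$. Subtract $\delta\,c_1(\mathcal L)$. The resulting class $a_i$ still maps to $A_i$, and it vanishes over $\overline\Omega$.

Hence all the $a_i$ vanish over some finite extension $\Omega'=\Omega[U]/(m)$, where $m$ is monic and irreducible of degree $d\geq1$.

\subsection{The comb}
Let $M(U_1,U_2)=U_2^d\,m(U_1/U_2)$. Consider the hypersurface
$$M(U_1,U_2)\,(T_1-\tau T_2)=c\,U_2^d\,T_2$$
in $\Pp^1\times\Pp^1\times\Aa^1$, with coordinates $U=U_1/U_2$, $T=T_1/T_2$ and $c$. Let $\cZ$ be the pullback of $\cS$ to this hypersurface by the coordinate $T$. It is projective over the line $\Aa^1$ with coordinate $c$, and has the following properties.

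\vskip 1mm
\noindent
$\bullet$ For $c\neq0$, the fiber $\cZ_c$ is $\cS_{\phi_c}$, where $\phi_c=\tau+c/m(U)$.

\noindent
$\bullet$ The closed subscheme $U=\infty$ of $\cZ$ is $Y\times\Aa^1$.

\noindent
$\bullet$ The fiber $\cZ_0$ is the union of the closed subschemes $Z'=\Pp^1\times Y$, given by $T=\tau$, and $Z''=\cS_{\Omega'}$, given by $m(U)=0$. Their intersection is $Y_{\Omega'}$.
\vskip 1mm

The pullback of $a_i$ to $Z'$ and the zero class on $Z''$ agree on $Y_{\Omega'}$. The Mayer--Vietoris sequence
$$H^2(\cZ_0,\mu_N)\longrightarrow H^2(Z',\mu_N)\oplus H^2(Z'',\mu_N)\longrightarrow H^2(Y_{\Omega'},\mu_N)$$
is exact, so they come from a class on $\cZ_0$. Its restriction to $U=\infty$ is $a_i$.

\subsection{Smoothing}
Let $O$ be the henselization of the local ring of $\Aa^1$ at $c=0$. By proper base change \cite[XII, Corollaire 5.5]{SGA4}, the restriction maps
$$H^2(\cZ_O,\mu_N)\to H^2(\cZ_0,\mu_N)\qquad\text{and}\qquad H^2(Y_O,\mu_N)\to H^2(Y,\mu_N)$$
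are isomorphisms. The first lifts our class to some $b_i\in H^2(\cZ_O,\mu_N)$. The second shows that the restriction of $b_i$ to $U=\infty$ is the pullback of $a_i$ to $Y_O$.

The classes $b_i$ and these equalities are already defined over a connected \'etale $\Aa^1$-scheme with an $\Omega$-point above $0$. Since $\Omega$ is large, this scheme has $\Omega$-points above infinitely many values $c\neq 0$. At such a point, the $b_i$ give classes in $\Br(\cS_{\phi_c})$ that restrict to the $A_i$.

Finally, the branch points of $\phi_c$ are among $\tau$ and the points $\tau+c/m(\xi)$ with $m'(\xi)=0$. Here $m(\xi)\ne0$, as $m$ is separable. So they avoid $\Delta$ for all but finitely many $c$. \qed

\section{Around the transfer and specialization theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:transfer}}

\subsubsection{An arithmetic surface}
Suppose that $R$ splits completely in a finite extension $F'/F$. Pull back all the data to the normalization of $\Gamma$ in $F'$ and to one valuation ring of $F'$ above $R$. The hypotheses are preserved, because the residue field is still $k$, and the conclusion over $F'$ implies the conclusion over $F$. We make two such replacements. The first is to adjoin the square root of a negative integer that is a square in $\Q_p$. After it, all closed points of $\Gamma$ have totally imaginary residue fields.

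Choose $\theta\in R$ whose residue is transcendental over $\F_p$. Then $R\cap\Q(\theta)=\Z[\theta]_{(p)}$. Let $\cG$ be the normalization in $F$ of the line $\Pp^1_\Z$ with coordinate $\theta$. It is finite over $\Pp^1_\Z$, and $R$ is its local ring along a prime divisor $V$ above $p$, with function field $k$.

By spreading out, there is an open set $\cG^\circ\subset\cG$ containing the generic point of $V$, over which $(Y_R,\ul A)$ extends to a smooth projective scheme $\cY$ with a tuple $\ul A\in\Br(\cY)^n$. We may remove from $\cG^\circ$ finitely many prime divisors other than $V$. So we may assume that $\cG^\circ$ misses the fibers above $\sP$, that $\cG^\circ_\Q\subset\Gamma$, and that $(\cY,\ul A)$ agrees with $(Y,\ul A)$ over $\cG^\circ_\Q$.

By (F3), there is a finite Galois extension $F_1/F$ over which $\ul A$ vanishes and every component of $Y_F$ has a point. Let $\cG_1$ be the normalization of $\cG$ in $F_1$, and let $\Gamma_1\subset\cG_1$ be the preimage of $\cG_\Q^\circ$. After removing further horizontal divisors from $\cG^\circ$, we have:
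\begin{equation}\label{eq:kill}
\text{$\ul A$ vanishes on $Y\times_\Gamma\Gamma_1$, and each component of $Y\times_\Gamma\Gamma_1$ has a section over $\Gamma_1$.}
\end{equation}

\subsubsection{The vertical divisors}
Let $V_1,\dots,V_j$ be the vertical prime divisors contained in $\cG\setminus\cG^\circ$. The second replacement arranges that they split completely in $F_1$.

Write $F_1=F[Z]/(q)$ with $q$ monic. By weak approximation, choose a monic $q^*\in F[Z]$ of the same degree, close to $q$ at the valuations of $V_1,\dots,V_j$, and close to a product of distinct linear factors at the valuation of $V$. Let $F'$ be a field factor of $F[Z]/(q^*)$. By Krasner's lemma, $V$ splits completely in $F'$, and every completion of $F'$ above some $V_i$ contains a copy of $F_1$. As $F_1/F$ is Galois, every valuation of $F'$ above some $V_i$ splits completely in $F_1F'$.

Replace $F$ by $F'$, $F_1$ by $F_1F'$, and $\cG^\circ$ by its preimage. Property \eqref{eq:kill} persists. The new surface is finite over the old one, so the new $V_i$ lie above the old $V_i$. They therefore split completely in the new $F_1$.

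It follows that each $V_i$ has a dense open subset $V_i^\circ$ over which $\cG_1\to\cG$ has a section with values in its \'etale locus. The complement of $\cG^\circ\cup\bigcup_iV_i^\circ$ is contained in a finite union $D$ of horizontal prime divisors and closed points. Add finitely many closed points to $D$, so that it meets $V$, contains $V\setminus\cG^\circ$, and contains the center of every place $v$ of $k$ with $Y_k(k_v)=\emptyset$. There are only finitely many such places, by Weil's bound and Hensel's lemma, since $Y_k$ is a multicurve.

Let $\Sigma$ be the finite set of places of $k$ centered on $V\cap D$. For $v\notin\Sigma$, the set $Y_k(k_v)$ is nonempty, and $\inv\ul A$ vanishes on it by properness and (F2). Since $\ul A$ obstructs $Y_k$, we obtain
\begin{equation}\label{eq:obs}
\sum_{v\in\Sigma}\inv\ul A(P_v)\neq0\qquad\text{for all }(P_v)\in\prod_{v\in\Sigma}Y_k(k_v).
\end{equation}

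\begin{lem}\label{lem:harmless}
Let $\gamma$ be a closed point of $\cG^\circ_\Q$ with residue field $L$. Let $w$ be a finite place of $L$ whose center $x\in\cG$ is not in $D$. Then $\inv\ul A$ vanishes on $Y_\gamma(L_w)$. If $x\notin\cG^\circ$, then every component of $Y_\gamma$ has an $L_w$-point.
\end{lem}

\begin{proof}
If $x\in\cG^\circ$, each $L_w$-point extends to an $\cO_w$-point of $\cY$, and (F2) applies. Otherwise $x$ lies in some $V_i^\circ$. By Hensel's lemma, $\Spec\cO_w\to\cG$ then lifts to $\cG_1$. So $\gamma$ lifts to $\Gamma_1(L_w)$, and both assertions follow from \eqref{eq:kill}.
\end{proof}

\subsubsection{A lemma on close local fields}
Let $O$ be a complete regular local ring of dimension two with finite residue field, and let $(y,z)$ be a regular system of parameters. Let $(y_e)_e$ be a sequence in $O$ that converges to $y$ for the adic topology of the maximal ideal. For large $e$, the fields
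$$E={\rm Frac}(O/yO)\qquad\text{and}\qquad E_e={\rm Frac}(O/y_eO)$$
are local fields with the same residue field and with uniformizer $z$.

\begin{lem}\label{lem:limit}
Let $\cY$ be a projective scheme over an open subset of $\Spec O$ containing the prime ideals $yO$ and $y_eO$, and let $\ul A\in\Br(\cY)^n$. Then for all large $e$,
$$\inv\ul A\big(\cY(E_e)\big)\subset\inv\ul A\big(\cY(E)\big),$$
where points are taken over $O$.
\end{lem}

\noindent
The proof is given in Section \ref{sec:limit}.

\subsubsection{Horizontal divisors close to $V$}
We construct horizontal divisors that meet $D$ only where $V$ does, and are highly tangent to $V$ there.

The image $D_0$ of $D$ in $\Pp^1_\Z$, with its reduced structure, is finite over $\Z$. So its Picard group is finite. For $N$ large and sufficiently divisible, $\cO(N)|_{D_0}$ is trivial and a generator lifts to a binary form of degree $N$. The locus of $\cG$ where this form does not vanish is an affine open set $\cW$ containing $D$.

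Choose $h\in\cO(\cW)$ vanishing on $D$ but not identically on $V$. By the approximation theorem for Krull domains, choose $g\in F$ with $\ord_V(g)=-1$ and no pole along any other prime divisor of $\cW$. For $e\geq1$, set
$$f_e=1+g\,h^e.$$

By Lipman's theorem \cite{Lip78} and further blow-ups, there is a proper birational morphism $\rho:\widetilde\cW\to\cW$ such that $\widetilde\cW$ and the strict transform $\widetilde V$ of $V\cap\cW$ are regular. The points of $\widetilde V\cap\rho^{-1}(D)$ correspond bijectively to the places $v\in\Sigma$; denote them by $x_v$. An exceptional prime divisor is either contained in $\rho^{-1}(D)$, and then $h$ vanishes on it, or is disjoint from $\rho^{-1}(D)$. So there is an integer $e_0$ such that $\widetilde V$ is the only polar divisor of $gh^{e_0}$ that meets $\rho^{-1}(D)$. Let $e\geq e_0+2$.

At a point of $\rho^{-1}(D)\setminus\widetilde V$, the function $gh^{e_0}$ is regular and $h$ vanishes. So $f_e$ is a unit there.

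At $x_v$, let $\fm$ be the maximal ideal and $y$ a local equation of $\widetilde V$. Set
$$y_e=yf_e=y+(ygh^{e_0})\,h^{e-e_0}.$$
Then $y_e\equiv y\pmod{\fm^{e-e_0}}$, so $y_e$ is a regular parameter. Moreover $\ord_V(y_e)=0$, so $(y_e)\neq(y)$. Hence exactly one component $C_{e,v}$ of the divisor of zeros of $f_e$ passes through $x_v$. It is regular at $x_v$, with local equation $y_e$.

No prime ideal $\mathfrak q$ equals $(y_e)$ for infinitely many $e$. Otherwise $y\in\bigcap_i(\mathfrak q+\fm^i)=\mathfrak q$, and so $\mathfrak q=(y)$. On the other hand, only finitely many prime divisors through $x_v$ lie above $p$ or above $\cG\setminus\cG^\circ$. Thus, for large $e$, the generic point $\gamma_{e,v}$ of $C_{e,v}$ is a closed point of $\cG^\circ_\Q$. The point $x_v$ defines a place $w_{e,v}$ of its residue field. If $O$ is the completed local ring at $x_v$, the completion at $w_{e,v}$ is the field $E_e$ of Lemma \ref{lem:limit}, and $E=k_v$.

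\subsubsection{End of proof of Theorem \ref{thm:transfer}}
Fix $e$ so large that all the above, and the conclusion of Lemma \ref{lem:limit}, hold for every $v\in\Sigma$. Let $\Lambda=\{\gamma_{e,v}\mid v\in\Sigma\}$; some of these points may coincide.

Let $\gamma\in\Lambda$, and let $w$ be a finite place of $\Q(\gamma)$ centered on $D$. Its center on $\widetilde\cW$ lies in $\rho^{-1}(D)$ and on a divisor of zeros of $f_e$. It is therefore one of the $x_v$, and $(\gamma,w)=(\gamma_{e,v},w_{e,v})$. Conversely, these pairs are centered on $D$ and are distinct for distinct $v$.

Suppose that $\ul A$ obstructs none of the $Y_\gamma$ with $\gamma\in\Lambda$. For each of them choose an adelic point whose invariants sum to zero, and add these relations. The infinite places are complex and contribute nothing. By Lemma \ref{lem:harmless}, neither do the finite places centered outside $D$. We are left with
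$$\sum_{v\in\Sigma}\inv\ul A(Q_v)=0,$$
where $Q_v$ is a point of $Y_{\gamma_{e,v}}$ over the completion at $w_{e,v}$. By Lemma \ref{lem:limit}, there are points $P_v\in Y_k(k_v)$ with $\inv\ul A(P_v)=\inv\ul A(Q_v)$. This contradicts \eqref{eq:obs}.

So (a) holds for some $\gamma\in\Lambda$, with $L=\Q(\gamma)$. The places of $L$ centered on $D$ lie above $p$. A place above $\sP$ is thus centered outside $D$, and also outside $\cG^\circ$. Assertion (b) follows from Lemma \ref{lem:harmless}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We need two lemmas on a curve $X$ over $K(T)$ with model $\pi:\cS\to\Pp^1_K$. For a nonzero prime ideal $\fp$ of $\cO_K$, let $R_\fp$ be the localization of $\cO_K[T]$ at $\fp\cO_K[T]$. It is a discrete valuation ring with residue field $\F_\fp(T)$. For almost all $\fp$, the curve $X$ extends to a smooth projective scheme over $R_\fp$. Its special fiber is a curve $X_\fp$ over $\F_\fp(T)$.

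\begin{lem}\label{lem:red}
Assume that $X$ is non-isotrivial of genus $\geq2$ and has no $\overline K(T)$-point. Then for almost all $\fp$, the curve $X_\fp$ is non-isotrivial and has no $\F_\fp(T)$-point.
\end{lem}

\begin{proof}
Choose $t_1,t_2\in K$ with smooth fibers that are not isomorphic over $\overline K$. The scheme of isomorphisms between models of these two fibers is of finite type over $\cO_K[1/N]$, for some $N$, and has empty generic fiber. So their reductions are not geometrically isomorphic for almost all $\fp$. The moduli map of $X_\fp$ is then nonconstant, which proves the first assertion.

For the second, we bound the degrees of sections uniformly in $\fp$, by Grauert's method \cite{Gra65}. The restriction $\cE$ of $\Omega^1_{\cS/K}$ to $X$ is an extension
$$0\to\cO_X\to\cE\to\omega_X\to0.$$
Its class is the Kodaira--Spencer class, which is nonzero since $X$ is non-isotrivial and the characteristic is zero. Let $\mathcal Q$ be a quotient line bundle of $\cE$ over $\overline{K(T)}$. If $\cO_X\to\mathcal Q$ is zero, then $\mathcal Q\simeq\omega_X$. Otherwise $\deg\mathcal Q\geq0$, and equality would split the extension. As $\deg\cE>0$ too, all nonzero quotient bundles of $\cE$ have positive degree. In characteristic zero this means that $\cE$ is ample \cite[Theorem 2.4]{Har71}.

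Fix an ample line bundle $H$ on $\cS$. For some $m\geq1$, the bundle $\Sym^m\cE\otimes H^{-1}$ is globally generated on $X$. Clearing denominators, we find an integer $a$ and finitely many global sections of
$$\Sym^m\Omega^1_{\cS/K}\otimes H^{-1}\otimes\pi^*\cO(a)$$
that generate this bundle above a dense open subset of $\Pp^1$. Spread everything out over $\cO_K[1/N]$. The same property then holds modulo almost all $\fp$.

For such a $\fp$, a rational point of $X_\fp$ extends to a section $\sigma$ of $\pi$ modulo $\fp$. The map $\sigma^*\Omega^1_\cS\to\Omega^1_{\Pp^1}$ is surjective, since $\pi\circ\sigma$ is the identity. So one of our global sections yields a nonzero section of the line bundle $(\Omega^1_{\Pp^1})^{\otimes m}\otimes\sigma^*H^{-1}\otimes\cO(a)$. Hence $\deg\sigma^*H\leq a-2m$.

The sections satisfying this bound are parametrized by a scheme of finite type over $\cO_K[1/N]$. It has no $\overline K$-point by hypothesis, so almost all its fibers are empty.
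\end{proof}

\begin{lem}\label{lem:local}
Assume that $X$ is geometrically locally soluble, and that the singular fibers of $\pi$ lie above $K$-points and have geometrically irreducible components. Then there is a finite set $\sP$ of prime numbers such that $\cS(E)\to\Pp^1(E)$ is surjective for every nonarchimedean local field $E\supset K$ with residue characteristic outside $\sP$.
\end{lem}

\begin{proof}
Remove from $\cS$ the points where $\pi$ is not smooth. In each singular fiber, keep one component of multiplicity one and remove the others. The remaining open set is smooth over $\Pp^1$ with nonempty geometrically integral fibers. It spreads out to a scheme with the same properties over $\Pp^1_{\cO_K[1/N]}$. By the Lang--Weil bounds in families \cite[Theorem 7.7.1]{Poo17}, its fibers over all sufficiently large finite fields have rational points. Since $\Pp^1(E)=\Pp^1(\cO_E)$, Hensel's lemma concludes.
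\end{proof}

We can now prove the theorem. Let $X$ be the disjoint union of the $X_i$, and $\cS$ that of their models. We may enlarge $K$, so we assume that Lemma \ref{lem:local} applies to every geometrically locally soluble $X_i$, with a common set $\sP$.

\subsubsection{The construction over a large field}
Choose $\fp$, above a prime $p\notin\sP$, such that Lemma \ref{lem:red} holds for all the $X_i$. By Proposition \ref{prop:CV}, some tuple of Brauer classes obstructs the multicurve $X_\fp$ over $k=\F_\fp(T)$.

Let $R^h$ be the henselization of $R_\fp$ and $\Omega$ its fraction field. By Lemma \ref{lem:lift}, this tuple lifts to a tuple $\ul A$ on the smooth model of $X$ over $R^h$. Write $\tau$ for the element $T$ of $\Omega$. It is transcendental over $K$, so it is not in $\Delta$, and the fiber of $\cS_\Omega$ at $\tau$ is $X_\Omega$. Since $\Omega$ is large, Theorem \ref{thm:comb} provides a nonconstant $\phi\in\Omega(U)$, unramified above $\Delta$ and with $\phi(\infty)=\tau$. It also provides $\ul B\in\Br((\cS_\Omega)_\phi)^n$ whose restriction to $U=\infty$ is $\ul A$.

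\subsubsection{Specialization}
The ring $R^h$ is a filtered union of discrete valuation rings $R$ with residue field $k$, whose fraction fields $F$ are finite over $K(T)$. For one of them, $\ul A$ is defined over $R$, while $\phi$, $\ul B$ and the equality $\ul B|_{U=\infty}=\ul A$ are defined over $F$.

Spread out $\tau$, $\phi$ and $\ul B$ over a smooth connected affine $K$-scheme $\Gamma$ with function field $F$. Shrink $\Gamma$ so that $\tau:\Gamma\to\Pp^1$ avoids $\Delta$, and so that $\phi:\Pp^1_\Gamma\to\Pp^1_\Gamma$ is finite, and \'etale above $\Delta$. Apply Theorem \ref{thm:transfer} to the pullback $Y$ of $\cS$ by $\tau$, with the classes $\ul B|_{U=\infty}$.

We obtain a totally imaginary number field $L$ and a point $\gamma\in\Gamma(L)$, which makes $L$ an extension of $K$. Specializing at $\gamma$ gives a nonconstant $\phi_\gamma\in L(U)$, unramified above $\Delta$, a projective morphism
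$$W=(\cS_L)_{\phi_\gamma}\longrightarrow\Pp^1_L,$$
and a tuple $\ul B\in\Br(W)^n$. This tuple obstructs the fiber $W_\infty=Y_\gamma$. Every component of $W_\infty$ has points at the places above $\sP$.

\subsubsection{Nearby fibers}
Let $\Sigma_L$ be a nonempty finite set of finite places of $L$ containing those above $\sP$. Take it so large that, for $w\notin\Sigma_L$, the map $\inv\ul B$ vanishes on $W(L_w)$ and $W_\infty(L_w)\neq\emptyset$. The first condition can be met because $\ul B$ is defined on the whole projective scheme $W$.

Let $w\in\Sigma_L$ and $I_w=\inv\ul B(W_\infty(L_w))$. By (F1), the points of $W(L_w)$ whose invariant is not in $I_w$ form a compact set. Its image in $\Pp^1(L_w)$ is closed and misses $\infty$. So there is a neighborhood $N_w$ of $\infty$ such that
\begin{equation}\label{eq:near}
\inv\ul B\big(W_u(L_w)\big)\subset I_w\qquad\text{for all }u\in N_w.
\end{equation}
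Shrink $N_w$ so that $\phi_\gamma(N_w)$ avoids $\Delta$. If $w$ lies above $\sP$, shrink it also so that every component of $W_u$ has an $L_w$-point for $u\in N_w$. The implicit function theorem allows this, since $W\to\Pp^1$ is smooth along $W_\infty$.

Let $u\in\Pp^1(L)$ lie in $N_w$ for all $w\in\Sigma_L$. Suppose that $W_u$ has an $L$-point. The sum of its invariants over $\Sigma_L$ is zero by reciprocity. By \eqref{eq:near} and the choice of $\Sigma_L$, the fiber $W_\infty$ then has an adelic point whose invariants sum to zero, which is impossible. Hence (a) holds for $t=\phi_\gamma(u)$.

Assertion (b) also holds for this $t$. The infinite places are complex, the places above $\sP$ are covered by the choice of $N_w$, and the other places are covered by Lemma \ref{lem:local}.

\subsubsection{The last base change}
As in \cite{CTP00}, it remains to map all of $\Pp^1(L)$ into the $N_w$. Let $\varpi\in L$ be a uniformizer at every $w\in\Sigma_L$. Then $|u^2-\varpi|_w\geq|\varpi|_w$ for all $u\in L_w$. Choose $\lambda\in L$ so large at every $w\in\Sigma_L$ that
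$$\psi(U)=\lambda\,(U^2-\varpi)$$
maps $\Pp^1(L_w)$ into $N_w$. Set $\varphi=\phi_\gamma\circ\psi$. Then (a) and (b) hold for every $t\in\varphi(\Pp^1(L))$. The branch points $\psi(0)$ and $\psi(\infty)$ of $\psi$ lie in $N_w$, hence outside $\phi_\gamma^{-1}(\Delta)$. So $\varphi$ is unramified above $\Delta$. \qed

\subsection{Proof of Corollary \ref{cor:main}}
(1) If $X$ has a $\overline K(T)$-point, take for $K_0$ a number field over which it is defined. If it has none, apply Theorem \ref{thm:main} over any proposed $K_0$; the set $\varphi(\Pp^1(L))$ is infinite.

(2) Let $M$ be the splitting field of $P_1\cdots P_s$ over $\overline K(T)$. Apply Theorem \ref{thm:main} with a set $\Delta$ containing the branch points of $M$, and view $\overline K(U)$ as an extension of $\overline K(T)$ through $T=\varphi(U)$. The extension $M\cap\overline K(U)$ of $\overline K(T)$ is everywhere unramified, hence trivial. As $M$ is Galois, the two extensions are linearly disjoint. So the $P_j(\varphi(U),Y)$ are irreducible over $\overline K(U)$. By Hilbert's theorem over $L$, they remain irreducible for infinitely many values $U=u\in L$. Take $t=\varphi(u)$. \qed

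\section{Proof of Lemma \ref{lem:limit}}\label{sec:limit}

Suppose that the lemma fails. Then for $e$ in an infinite set, there is a point $P_e\in\cY(E_e)$ whose invariant is not in $\inv\ul A(\cY(E))$. Fix a nonprincipal ultrafilter on this set; ``almost all $e$'' now refers to it. We construct a point $P\in\cY(E)$ with the same invariant as almost all the $P_e$.

\subsection{A henselian ring with residue field $E$}
Let $E^*$ be the ultraproduct of the fields $E_e$, and $O^*\subset E^*$ that of the rings $O/y_eO$. Then $O^*$ is an $O$-algebra and a henselian valuation ring of $E^*$. Set
$$B=O^*[1/z],\qquad \mathfrak n=\bigcap_{j\geq1}z^jO^*.$$
The ring $B$ is a valuation ring of $E^*$ with maximal ideal $\mathfrak n$. It is henselian because it contains $O^*$ \cite[Corollary 4.1.4]{EP05}.

For each $j$, Nakayama's lemma shows that the ideals $(y_e,z^j)$ and $(y,z^j)$ of $O$ coincide for large $e$. Since $O/(y,z^j)$ is finite, it follows that $O^*/z^jO^*=O/(y,z^j)$. We get maps
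$$O\longrightarrow O^*/\mathfrak n\hookrightarrow\varprojlim_j O/(y,z^j)=O/yO,$$
whose composite is the natural surjection. Hence $O^*/\mathfrak n=O/yO$, and $B/\mathfrak n=E$ as $O$-algebras.

In particular the closed point of $\Spec B$ maps to $yO$, so $\Spec B$ maps into the open set over which $\cY$ is projective. The $P_e$ define a point $P^*\in\cY(E^*)$, which lies in $\cY(B)$ by the valuative criterion. Let $P\in\cY(E)$ be its reduction.

\subsection{Comparison of the invariants}
Let $A$ be one of the $A_i$, and write $\inv A(P)=a/N$. Let $O'$ be the finite \'etale $O$-algebra lifting the extension of degree $N$ of the residue field, and let $\sigma$ be its Frobenius automorphism. The cyclic algebra $(O'[1/z],\sigma,z^a)$ defines a class $A'\in\Br(O[1/z])$. Since $z$ is a uniformizer of $E$ and of the $E_e$, the class $A'$ has invariant $a/N$ over each of these fields.

The class $A(P^*)-A'\in\Br(B)$ vanishes in $\Br(E)$. By (F2) it is zero, and so it vanishes in $\Br(E^*)$. The splitting of a central simple algebra of given degree is a first-order condition on its structure constants. By \L o\'s's theorem, $A(P_e)=A'$ in $\Br(E_e)$ for almost all $e$. For these $e$ we have $\inv A(P_e)=a/N$.

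\subsection{Conclusion}
Applying this to $A_1,\dots,A_n$ gives $\inv\ul A(P_e)=\inv\ul A(P)$ for almost all $e$. This contradicts the choice of the $P_e$. \qed

\end{document}
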